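# The double scaling limit of a singular Laguerre β-ensemble and the quantum Painlevé I equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the β-ensemble with potential $\lambda-\log\lambda+t/\lambda$, continued analytically to $t<0$. Its partition function is the moment generating function of the Wigner time delay. For every $\beta>0$ we prove that it has a double scaling limit at the critical value of $t$. The limit is an entire function $\mathcal Z_\beta$ of order $5/2$, defined by a distinguished solution of the quantum Painlevé I equation, and $\mathcal Z_2$ is the $\tau$-function of the tritronquée solution of Painlevé I. We determine all prefactors, and the convergence is locally uniform in the complex plane, zeros included. The proof rests on a parabolic equation, valid at finite $n$, which we analyse on a moving complex contour.

## 1. Introduction and statement of results

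Fix $\beta>0$, and put $\kappa=\beta/2$ and $N=\kappa n$. For $t\ge0$ let
$$Z_n(t)=\int_{\mathbb R_+^n}\prod_{i<j}|\lambda_i-\lambda_j|^{\beta}\prod_{i=1}^n\lambda_i^Ne^{-N(\lambda_i+t/\lambda_i)}\,d\lambda_i,\qquad M_n(t)=\frac{Z_n(t)}{Z_n(0)}.\tag{1.1}$$
The integral diverges for $t<0$, but $M_n$ continues analytically around the origin. We study it at $t=e^{-i\pi}T$; continuing the other way gives the complex conjugate. When $\beta=2$, this continuation is a normalized Hankel determinant for a complex weight, namely the case $\alpha=0$ of Xu, Dai and Zhao [23].

The problem comes from quantum transport. By Brouwer, Frahm and Beenakker [7], the $\lambda_i$ at $t=0$ are the rescaled inverse proper delay times of a chaotic cavity, with $\beta=1,2,4$ according to its symmetry. Thus $M_n$ is the Laplace transform of the law of the Wigner time delay. Texier and Majumdar [22] found that for $t<0$ the Coulomb gas has a metastable state supported on an interval $[a,b]$. This state disappears at $T=T_c$, where
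$$T_c=\tfrac34(2^{1/3}-1)^2,\qquad a_c=\tfrac12(3-2^{1/3}-2^{2/3}),\qquad b_c=\tfrac32(1+2^{1/3}+2^{2/3}),$$
and where its density vanishes like $(\lambda-a_c)^{3/2}$. The critical point is the same for all $\beta$. For $\beta=2$, it was shown in [23] that the second logarithmic derivative of $M_n$ near $T_c$ is described by a Painlevé I transcendent, away from the poles of that transcendent.

An edge exponent $3/2$ is also the critical point of two-dimensional pure gravity. For $\beta=2$, the double scaling limit at such a point has been established by Riemann–Hilbert methods for quartic and cubic potentials [11, 10, 1, 2]; see [9] for higher critical edges. For $\beta=1,4$, formal continuum limits lead to Painlevé I coupled to a Riccati equation [6, 16, 14]. Continuum limits of this kind were recently derived for a cubic model of disordered wires [13, 12]. For general $\beta$, deformations of the Painlevé I $\tau$-function are studied through series expansions in gauge theory [19, 4]. Rigorous expansions of β-ensemble partition functions are available off criticality: Borot and Guionnet [5] treat real potentials, and Guionnet, Kozlowski and Little [15] treat complex polynomial potentials with even $\beta$. We know of no proof that a double scaling limit of Painlevé I type exists for any $\beta\neq2$. The measure is complex, and for general $\beta$ there is no Riemann–Hilbert problem.

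In this paper we prove that the limit exists for (1.1) for every $\beta>0$, and we identify it.

### 1.1 A model problem for quantum Painlevé I

The quantum Painlevé I equation, with Planck constant $1/\kappa$, is
$$\partial_s\Psi=\frac1{2\kappa}\partial_x^2\Psi-\kappa(2x^3+sx)\Psi.\tag{1.2}$$
Its classical limit is $y''=6y^2+s$, and for $\kappa=1$ it is related to the Lax pair of that equation [21]. For $s<0$ the potential has a local minimum at $x_0=\sqrt{-s/6}$. We want the solution that sits in this well as $s\to-\infty$. Put
$$\nu=\frac\kappa2-\frac34,\qquad \chi=\frac1{48}\Big(11\kappa-21+\frac{11}\kappa\Big),\qquad \theta(x,s)=\tfrac45x^{5/2}+sx^{1/2},$$
$$\vartheta=\tfrac45(x+2x_0)^{3/2}(x-3x_0),\qquad e^{\ell_1}=(x+2x_0)^{-1/4}\big(\sqrt{x+2x_0}+\sqrt{3x_0}\big)^{\kappa-1},$$
$$Z^{(0)}(s)=(-s)^{-\chi}\exp\Big(-\tfrac{48}5\kappa x_0^5-\tfrac{24\sqrt3}5(\kappa-1)x_0^{5/2}\Big),\qquad \Psi^{(0)}=Z^{(0)}e^{-\kappa\vartheta+\ell_1}.$$

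The potential is unbounded below, so we work on a complex contour, as one does for the resonances of the cubic oscillator [8]. Fix a smooth convex function $h_0$ with $h_0(r)=0$ for $r\le2$ and $h_0(r)=r-3$ for $r\ge4$. With the absolute constants $m\in(0,1)$ and $\delta>0$ of Lemma 4, let
$$\mathcal C=\{1-r-im\delta\,h_0(r/\delta):r\in\mathbb R\}.$$
This curve comes from $+\infty$ along the real axis, passes through $1$, and goes to infinity in the third quadrant.

### 1.2 Statement of main results

We first construct the limiting function.

**Theorem 1.** *For each $\beta>0$, equation (1.2) has exactly one entire solution $\Psi_\beta(x,s)$ such that, as $s\to-\infty$,*

1. *$\|\Psi_\beta(\cdot,s)\|_{L^2(x_0\mathcal C)}=O\big(x_0^{-1/8}\Psi^{(0)}(x_0,s)\big)$;*
2. *for every $K$, $\Psi_\beta/\Psi^{(0)}\to1$ uniformly for real $x$ with $|x-x_0|\le Kx_0^{-1/4}$.*

*The limit*
$$\mathcal Z_\beta(s)=\lim_{x\to+\infty}x^{-\nu}e^{\kappa\theta(x,s)}\Psi_\beta(x,s)\tag{1.3}$$
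*exists locally uniformly for $s\in\mathbb C$. It is entire of order $5/2$ and has infinitely many zeros. As $s\to-\infty$ it has an asymptotic expansion*
$$\mathcal Z_\beta(s)\sim Z^{(0)}(s)\exp\Big(\sum_{j\ge3}c_j(\beta)(-s)^{5(2-j)/4}\Big).\tag{1.4}$$

Next we introduce the scaling parameters
$$k=a_c(b_c-a_c),\qquad \epsilon=\Big(\frac{16}{kn^2}\Big)^{1/5},\qquad \mu=\frac{\epsilon^2}2.$$
Section 3.1 defines algebraic functions $E_j(T)$, independent of $n$, by an explicit recursion. Let $F_j(T)=\int_0^TE_j(T')\,dT'/T'$, and put
$$P_n(s)=\kappa n^2\big[F_0+\mu sE_0+\tfrac12\mu^2s^2T_cE_0'\big]_{T=T_c}+n\big[F_1+\mu sE_1\big]_{T=T_c},$$
$$\log C_\beta=\lim_{T\uparrow T_c}\big[\kappa^{-1}F_2(T)+\chi\log\log(T_c/T)\big],\qquad \mathcal N_n(s)=C_\beta\,\mu^{-\chi}e^{P_n(s)}.$$

Our main result is the following.

**Theorem 2.** *For every $\beta>0$,*
$$\lim_{n\to\infty}\frac{M_n(e^{-i\pi}T_ce^{\mu s})}{\mathcal N_n(s)}=\mathcal Z_\beta(s)\tag{1.5}$$
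*locally uniformly for $s\in\mathbb C$. For $\beta=2$, the function $-(\log\mathcal Z_2)''$ is the tritronquée solution of $y''=6y^2+s$ that appears in [23] for $\alpha=0$.*

We also obtain the full $1/n$ expansion, uniformly up to the critical window.

**Theorem 3.** *For every $\beta>0$ and $J\ge2$ there is a constant $C$ such that, whenever $T>0$ and $n(T_c-T)^{5/4}\ge C$,*
$$M_n(e^{-i\pi}T)=\exp\Big(\frac1\kappa\sum_{j=0}^JN^{2-j}F_j(T)\Big)\Big(1+O\big([n(T_c-T)^{5/4}]^{1-J}\big)\Big).$$

**Remark 1.** By Hurwitz's theorem, the rescaled zeros of $M_n$ near $t=-T_c$ converge to the zeros of $\mathcal Z_\beta$. Hence zeros accumulate at the critical point on the scale $n^{-4/5}$ for every $\beta$. For $\beta=2$ they correspond to the poles excluded in [23].

**Remark 2.** We expect $\mathcal Z_\beta$ to be universal, but we prove (1.5) only for the weight (1.1). We do not treat the superpositions of two contours which, for $\beta=2$, give the other tronquée solutions.

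The paper is organized as follows. Section 2 derives a parabolic equation at finite $n$, and Section 3 constructs its formal solution. Section 4 shows that the true solution follows the formal one up to the critical window and remains under control across it. The theorems are proved in Section 5. Positive constants $c,C$ may depend on $\beta$ and $J$, but not on $n$ or $T$, and $n$ is always large.

## 2. Finite $n$ and the quantum Painlevé III equation

For $t>0$ and $z<0$, let $\psi$ be obtained from $M_n(t)$ by inserting the factor $\prod_i(1-z/\lambda_i)^{-\kappa}$ in the integral $Z_n(t)$. Averages of this kind solve quantum Painlevé equations; see Nagoya [18] and Rumanov [20]. Bloemendal and Virág [3] characterized the Tracy–Widom laws by a related equation. We derive the version that we need.

**Lemma 1.** *The function $\psi$ continues from $\arg z=\pi$, $\arg t=0$ to a holomorphic function $\psi(z,T)$, where $t=e^{-i\pi}T$, on the domain $-\pi/4<\arg z<5\pi/4$, $|\arg T|<\pi/4$. On closed subsectors in $z$, and locally uniformly in $T$, it is bounded and smooth up to $z=0$. Moreover $\psi(0,T)=M_n(e^{-i\pi}T)$, and*
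$$\kappa T\psi_T=z^2\psi_{zz}+N(z^2-z+T)\psi_z+N^2z\psi.\tag{2.1}$$
*For $0<T\le1$ and $0\le\arg z\le\pi$,*
$$|\psi-1|\le e^{Cn^2\log n}\min(1,|z|+T).\tag{2.2}$$

*Proof.* Order the variables and write $(\lambda_j-\lambda_i)^{2\kappa}=\lambda_j^{2\kappa}(1-\lambda_i/\lambda_j)^{2\kappa}$. Let $\varphi$ be smooth and monotone, with $\varphi(r)=-3\pi/4$ for $r\le1$ and $\varphi(r)=-\pi/4$ for $r\ge2$. Substitute $\lambda_i=r_ie^{i\xi\varphi(r_i)}$.

For $\xi$ in a thin complex neighbourhood of $[0,1]$, $|\lambda_i|$ increases with $r_i$. The integral is therefore holomorphic in $(\xi,t,z)$ near every point with
$$0\le\xi\le1,\qquad |\arg t+3\pi\xi/4|<\pi/2,\qquad -\pi\xi/4<\arg z<2\pi-3\pi\xi/4.$$
For small imaginary $\xi$ the substitution is a real change of variables. So the integral does not depend on $\xi$, and $\xi=1$ gives the continuation.

At $\xi=1$, the factor $|1-z/\lambda|$ is bounded below on closed subsectors, and $e^{NT/\lambda}$ vanishes to infinite order at $\lambda=0$. This gives boundedness and smoothness. Since $|\lambda_i-\lambda_j|\le(1+r_i)(1+r_j)$, the unnormalized integral and its first derivatives in $z$ and $T$ are at most $e^{Cn^2}$ in the range of (2.2). Restricting $\lambda_i$ to $[1+i/n,\,1+(i+\frac12)/n]$ gives $Z_n(0)\ge e^{-Cn^2\log n}$. Letting $t\to0$ along $\arg t=-3\pi/8$ shows that $\psi(0,0)=1$. This proves (2.2).

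It suffices to prove (2.1) for $t>0$ and $z<0$. Let $\langle\cdot\rangle$ denote integration against the integrand of $\psi$, and put $w_l=\sum(\lambda_i-z)^{-l}$ and $q_l=\sum\lambda_i^{-l}$. Then
$$\psi_z=\kappa\langle w_1\rangle,\qquad \psi_{zz}=\kappa\langle\kappa w_1^2+w_2\rangle,\qquad \psi_t=-N\langle q_1\rangle.$$
Integration by parts along the fields $\sum\partial_{\lambda_i}$ and $\sum(\lambda_i-z)^{-1}\partial_{\lambda_i}$ gives
$$\langle(N+\kappa)q_1+Ntq_2\rangle=\langle Nn+\kappa w_1\rangle,$$
$$\langle\kappa w_1^2+w_2\rangle=\Big\langle\Big(\frac{N+\kappa}z-N+\frac{Nt}{z^2}\Big)w_1-\frac{Nt}{z^2}q_1-\frac{(N+\kappa)q_1+Ntq_2}z\Big\rangle.$$
Substituting the first identity into the second yields (2.1). ∎

Now put $y=\log z$, $\tau=\kappa^{-1}\log T$, and
$$\Phi=e^G\psi,\qquad G=\tfrac N2(z-T/z)-\tfrac{N+1}2\log z.$$
Then (2.1) becomes
$$\Phi_\tau=\Phi_{yy}-W\Phi,\qquad W=N^2U+\frac N2\Big(1+(\kappa-2)\frac Tz\Big)+\frac14,\tag{2.3}$$
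where $U(z,T)=\frac14(z-1+T/z)^2-z$.

## 3. Equilibrium measure and the formal solution

### 3.1 The expansion below the critical point

Let $p_c\approx0.115$ be the real root of $1-9p+3p^2-3p^3$. For $0\le p\le p_c$ put
$$v=\frac{1-3p}{1-p^2},\qquad z_0=pv,\qquad T=pv^2,$$
so that $z_0(3-z_0)=v(1-v)$. Let $a<b$ be the roots of $z^2-(6-2z_0)z+v^2$, and set
$$Y=\sqrt{(a-z)(b-z)},\qquad R=(z_0-z)Y,\qquad \Omega=Y(z_0).$$
Comparing coefficients shows that
$$Q(z,T):=U(z,T)-U(z_0,T)=\tfrac14(1-z_0/z)^2(a-z)(b-z).\tag{3.1}$$
Also
$$\Omega^2=3z_0^2-6z_0+v^2=\frac{v(1-9p+3p^2-3p^3)}{1-p^2},\qquad \frac{dT}{dp}=\frac{\Omega^2}{1-p^2}.$$
Hence $T$ increases from $0$ to $T_c$, and $z_0=a=a_c$, $b=b_c$ at $p=p_c$. Near $T_c$, the functions $z_0,v,a,b$ are analytic in $\sqrt{T_c-T}$. On the whole range,
$$a-z_0\asymp\sqrt{T_c-T},\qquad z_0\asymp T,\qquad z_0<0.077,\qquad b>5.4.$$
The equation $\Omega=0$ gives $k=v_c^2-a_c^2=2v_c(2v_c-1)$, where $v_c=\sqrt{a_cb_c}$.

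We look for a formal solution of (2.1) of the form
$$\log\psi=\sum_{j\ge0}N^{1-j}S_j(z,T)+\frac1\kappa\sum_{j\ge0}N^{2-j}F_j(T),\qquad S_j(0,T)=0,\quad TF_j'=E_j.\tag{3.2}$$
Primes on $S_j$ denote $z$-derivatives. The leading equation is $z^2S_0'^2+(z^2-z+T)S_0'+z=E_0$, and we take
$$S_0'=\frac{R-z^2+z-T}{2z^2},\qquad E_0=-U(z_0,T),\qquad TE_0'=\tfrac v2(1-z_0-v).$$
The function $S_0'$ is holomorphic at $z=0$. It is the Stieltjes transform of the equilibrium density $(\lambda-z_0)\sqrt{(\lambda-a)(b-\lambda)}/(2\pi\lambda^2)$ of [22]. For $j\ge1$ the equation is
$$RS_j'=E_j+\kappa T\partial_TS_{j-1}-z^2\Big(S_{j-1}''+\sum_{i=1}^{j-1}S_i'S_{j-i}'\Big),\tag{3.3}$$
and we define $E_j$ by requiring the right-hand side to vanish at $z=z_0$. In particular $E_j(0)=0$.

Differentiating $R^2=4z^2(U+E_0)$ gives $\partial_TR=-v^{-1}z^2\partial_z(Y/z)$, and therefore
$$T\partial_TS_0=\frac{z_0(v-Y)}{2z}-\frac{1-v}2.\tag{3.4}$$
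With this, (3.3) for $j=1$ gives $E_1=\frac12(1-\kappa)(2v-1-\Omega)$ and
$$S_1'=-\frac{Y'}{2Y}+\frac{1-\kappa}2\,\frac{Y-\Omega}{R}+\Big(1-\frac\kappa2\Big)\frac{Y-v}{zY}.$$
The function $\Pi(z,w)=\sqrt{(a-z)(b-w)}+\sqrt{(b-z)(a-w)}$ satisfies $\partial_z\log\Pi=\frac{Y(w)-Y(z)}{2(w-z)Y(z)}$. Hence
$$e^{S_1}=\Big(\frac vY\Big)^{1/2}\Big(\frac{\Pi(z,z_0)}{\Pi(0,z_0)}\Big)^{\kappa-1}\Big(\frac{\Pi(z,0)}{2v}\Big)^{2-\kappa}.\tag{3.5}$$

We measure the distance to criticality by
$$d=\delta\Big(\frac{T_c-T}{3T_c}\Big)^{1/2},\qquad \omega=Nd^{1/2},\qquad A=\omega d^2\asymp n(T_c-T)^{5/4}.\tag{3.6}$$

**Lemma 2.** *Let $0\le T<T_c$ and $0\le z\le(z_0+a)/2$. Then $|S_1'|\le C/(a-z)$ and $|\partial_TS_1|\le Cd^{-2}$. For each $j\ge2$,*
$$|E_j|\le CTd^{3-5j/2},\qquad |S_j'|\le Cd^{3-5j/2}(a-z)^{-3/2},\qquad |\partial_TS_j|\le Cd^{1/2-5j/2}.$$
*In the bounds for $S_j$, $j\ge1$, each further derivative in $z$ or $T$ costs a factor $C/(a-z)$ or $Cd^{-2}$, respectively.*

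*Proof.* We prove the bounds on the polydiscs $|z'-z|<c(a-z)$, $|T'-T|<c'(T_c-T)$, where $c'\ll c$ and both constants shrink at each step. Derivatives are then handled by Cauchy's estimates.

For $j=1$ the bounds follow from (3.5), since $\partial_Ta$, $\partial_Tb$ and $\partial_Tz_0$ are $O(1/d)$. For $j\ge2$, by induction every term on the right of (3.3) is $O(d^{3-5j/2})$. We divide by $R$, using the maximum modulus principle on a disc of radius comparable to $d$ around $z_0$. This bounds $S_j'$, and integration gives $S_j=O(d^{5/2-5j/2})$. The factor $T$ in the bound for $E_j$ comes from $E_j(0)=0$. ∎

Let $\psi_0$ be defined by (3.2) with both sums stopped at $j=J\ge2$, and put $\Phi_0=e^G\psi_0$. The residual $\rho=\Phi_0^{-1}(\partial_y^2-W-\partial_\tau)\Phi_0$ consists of terms from (3.3) with $J<j\le2J$, multiplied by $N^{2-j}$. Each of them contains a factor $T$ or $z^2$. So, for $A\ge1$ and $0\le z\le z_0e^d$,
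$$|\rho|\le\bar\rho:=CTd^{-2}A^{1-J},\qquad \int_{-\infty}^\tau\bar\rho\,d\tau'\le CA^{1-J}.\tag{3.7}$$

### 3.2 The critical scaling

From now on the variables $x$ and $s$ are defined by
$$z=a_ce^{-\epsilon x},\qquad T=T_ce^{\mu s}.$$
At the critical point $\partial_yU=\partial_y^2U=0$, $\partial_y^3U=-3k/2$ and $T\partial_T\partial_yU=-k/4$. Since $kn^2\epsilon^5=16$,
$$\mu\kappa^{-1}N^2\big(U(z,T)-U(a_c,T)\big)=\kappa(2x^3+sx)+O(\epsilon)\tag{3.8}$$
locally uniformly. For $s<0$ it follows that $z_0=a_c(1-\epsilon x_0)+O(\epsilon^2)$ and $a=a_c(1+2\epsilon x_0)+O(\epsilon^2)$. Also $d/\epsilon\to\delta x_0$.

Let $\Sigma=\frac12(z-T/z-\log z)+S_0$, so that $G+NS_0=N\Sigma-\frac12\log z$. Let $\Sigma_c$ be its value at $(a_c,T_c)$, and put
$$c_*=v_c^{1/2}k^{-1/4}\Big(\frac{\sqrt k}{2v_c}\Big)^{2-\kappa},\qquad \mathcal K_n(s)=\mathcal N_n(s)\,c_*\epsilon^\nu a_c^{-1/2}e^{N\Sigma_c-N\mu(1-v_c)s/2}.$$

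**Lemma 3.** *The limit defining $C_\beta$ exists. There are constants $c_j$ such that, as $n\to\infty$, locally uniformly in a complex neighbourhood of $\{x>0,\ s<0\}$,*
$$\frac1{\mathcal N_n(s)}\exp\Big(\frac1\kappa\sum_{j=0}^JN^{2-j}F_j\Big)\to Z^{(0)}(s)\exp\Big(\sum_{j=3}^Jc_j(-s)^{5(2-j)/4}\Big).\tag{3.9}$$
*For $J=2$ we also have $\Phi_0/\mathcal K_n\to\Psi^{(0)}e^{\ell_2}$, where $\ell_2$ is $x_0^{-5/2}$ times a function of $x/x_0$.*

*Proof.* We have $\partial_y\Sigma=R/(2z)$ and, by (3.4), $T\partial_T\Sigma=-z_0Y/(2z)-(1-v)/2$. Moreover
$$\frac{n\epsilon R}{2z}\to2(x-x_0)\sqrt{x+2x_0}=\vartheta_x,\qquad \frac{n\mu Y}2\to\sqrt{x+2x_0}=\vartheta_s.$$
Integrating from $(x,s)=(0,0)$, and using (3.5) for $S_1$, we get
$$N\Sigma=N\Sigma_c-\tfrac12N\mu(1-v_c)s-\kappa\vartheta+o(1),\qquad S_1=\log(c_*\epsilon^\nu)+\ell_1+o(1).$$

For $j\ge2$ multiply (3.3) by $\mu\kappa^{-1}N^{2-j}$. By induction, $\mu\kappa^{-1}N^{2-j}E_j\to e_j$ and $N^{1-j}S_j\to\ell_j$, where
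$$\vartheta_x\,\partial_x\ell_j=\frac1{2\kappa}\Big(\partial_x^2\ell_{j-1}+\sum_{i=1}^{j-1}\partial_x\ell_i\,\partial_x\ell_{j-i}\Big)-\partial_s\ell_{j-1}-e_j,\qquad \ell_j(+\infty,s)=0.$$
Lemma 2 justifies passing to the limit in $S_j=\int_0^zS_j'$ and, for $j\ge3$, in the integral defining $F_j$. By homogeneity, $e_j$ is a multiple of $(-s)^{3/2-5j/4}$, and $\ell_2$ has the stated form.

At $x=x_0$ one finds
$$\partial_x\ell_1=\frac{\kappa-2}{12x_0},\qquad \partial_x^2\ell_1=\frac{7-3\kappa}{144x_0^2},\qquad \partial_s\ell_1=\frac{7-5\kappa}{144x_0^2},$$
so $e_2=-\chi/s$. By (3.5), $E_2$ is meromorphic in $(T_c-T)^{1/4}$ near $T_c$. Hence
$$E_2=\frac{\kappa\chi}{\log(T_c/T)}+O\big((T_c-T)^{-3/4}\big).$$
Thus $C_\beta$ exists, and $e^{F_2/\kappa}\sim C_\beta(-\mu s)^{-\chi}$.

Finally, (3.8) and the formula for $E_1$ give
$$\partial_s(\kappa n^2F_0+nF_1-P_n)\to4\kappa x_0^3+(\kappa-1)\sqrt{3x_0}.$$
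Integrating from $s=0$ gives the exponential factor in $Z^{(0)}$. ∎

## 4. Stability analysis on a complex contour

On the real axis $Q$ is negative between $a$ and $b$, so the well at $z_0$ is only a local minimum. We bend the $y$-axis so that the well becomes the global minimum of $\operatorname{Re}Q$. We keep the slope below $1$, so that (2.3) remains parabolic.

### 4.1 The contour

Fix a smooth function $H$ with $0\le H'\le1$, $H(r)=r$ for $r\le3$, and $H(r)=\pi$ for $r\ge4$. Put $y_0=\log z_0$ and
$$\gamma(r,\tau)=y_0+r+ih(r,\tau),\qquad h=H\big(m\,d\,h_0(r/d)\big),\qquad r\in\mathbb R.\tag{4.1}$$

**Lemma 4.** *There are absolute constants $m\in(0,1)$ and $\delta,c>0$ such that, for $0<T<T_c$ and $z=e^{\gamma}$,*
$$|\arg Q|\le\pi/2-c\ \ (r\ne0),\qquad |a-z|\ge cd,\qquad |b-z|\ge c.$$
*Moreover $|z-z_0|\le(a-z_0)/10$ for $|r|\le2d$.*

*Proof.* For $r\le2d$ the point $z$ is real and $Q\ge0$. For $r>2d$ we have $0\le h\le\min(\pi,mr)$. Put $\sigma=\arg(1-z_0/z)$. Then
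$$0\le\tan\sigma=\frac{\sin h}{e^r-\cos h}\le m,\qquad \arg Q=2\sigma+\arg(a-z)+\arg(b-z).$$
The last two arguments are nonpositive, so $\arg Q\le2\arctan m<\pi/2$.

For the lower bound, $\arg(a-z)\ge\arg(z_0-z)=\sigma+h-\pi$ gives
$$\arg Q\ge3\sigma+h-\pi+\arg(b-z).\tag{4.2}$$
If $h\ge3$, the right-hand side is at least $-2(\pi-3)$.

Next consider a point with $h=r\le3$. We use the product formula for $\sinh$ in the identity $1-e^{-\eta}=2e^{-\eta/2}\sinh(\eta/2)$, with $\eta=(1+i)h$. It gives
$$\sigma=\frac\pi4-\frac h2+\sum_{l\ge1}\arctan\frac{h^2}{2\pi^2l^2}\ge\frac\pi4-\frac h2+\frac{0.9\,h^2}{12}.$$
Thus $3\sigma+h\ge3\pi/4-0.28$. Also $|z|<1.7$, so $\arg(b-z)>-0.33$, and (4.2) gives $\arg Q>-\pi/2+0.17$. By continuity there is $m'<1$ such that $|z|<1.7$ and $\arg Q\ge-\pi/2+0.1$ whenever $m'r\le h\le\min(r,3)$.

Choose $m\in(m',1)$, and then $K_0\ge4$ with $m(1-3/K_0)\ge m'$. The estimates above now cover all $r\ge K_0d$. Finally choose $\delta$ so small that $|z-z_0|\le(a-z_0)/10$ for $|r|\le K_0d$. In that range $\arg Q\ge-1/4$.

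The bound on $|a-z|$ holds because $h\ge cd$ for $r\ge K_0d$. The bound on $|b-z|$ holds because either $|z|<1.7$ or $h\ge3$. ∎

### 4.2 A stability lemma

We state the lemma abstractly, because it will be applied both to (2.3) and to (1.2). Let $\Phi$ be a holomorphic solution of $\Phi_\tau=\Phi_{yy}-W\Phi$ near contours $\gamma=y_0(\tau)+r+ih(r,\tau)$, for $\tau\le\tau_1$. Let $d(\tau)$ and $\omega(\tau)$ be positive. Put $\ell=\omega^{-1/2}$ and $A=\omega d^2$, and denote $\tau$-derivatives by dots. We make three assumptions.

**(H1)** $A$ is nonincreasing and $\int_{-\infty}^{\tau_1}\omega=\infty$. Also $h=0$ for $r\le2d$, $|h_r|\le m<1$, and
$$|h_{rr}|+|h_\tau|+|\dot y_0|+|\dot d|+d|\dot\omega|/\omega\le C/d.$$

**(H2)** $W$ is real for real $y$, and $\operatorname{Re}W(\gamma,\tau)-W(y_0,\tau)\ge c\omega^2\min(r^2,d^2)-C\omega$.

**(H3)** On $|r|\le d$ there is a positive function $\Phi_0(y_0+r,\tau)=\mathcal M(\tau)e^{-\phi(r,\tau)}$ whose residual satisfies $|\rho|\le\bar\rho(\tau)\le C\omega$, and
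$$\phi(0,\tau)=0,\qquad |\phi_r(0,\tau)|\le C/d,\qquad c\omega\le\phi_{rr}\le C\omega,\qquad |\phi_\tau|\le C\omega.$$

Define
$$f=\frac{\Phi(\gamma,\tau)}{\mathcal M},\qquad u=\frac\Phi{\Phi_0},\qquad I(\tau)=\ell^{-1/2}\|f\|_{L^2(dr)},\qquad u^*(\tau)=\sup_{\tau'\le\tau}\ \sup_{|r|\le K\ell(\tau')}|u|.$$

**Lemma 5.** *There are constants $K,A_0,c,C$, depending only on those in (H1)–(H3), with the following property. Suppose that $A\ge A_0$ and that $I$ is bounded on $(-\infty,\tau_1]$. Then $u^*$ is finite, and:*

*(a) $I(\tau)\le Cu^*(\tau)$, and $|u|\le Cu^*(\tau)e^{\phi}$ for $|r|\le d$.*

*(b) Let $u_0\in\{0,1\}$, and suppose $|u-u_0|\le\delta_0e^{3\phi/2}$ on $|r|\le d$ at time $\tau_0$. Then, for $\tau\ge\tau_0$ and $|r|\le d$,*
$$|u-u_0|\le C\big[\delta_0+(u^*(\tau)+u_0)\,\mathcal E(\tau)\big]e^{3\phi/2},\qquad \mathcal E(\tau)=e^{-cA(\tau)}+\int_{\tau_0}^\tau(\bar\rho+\omega e^{-cA}).$$

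*Proof.* By (H3), $\phi\ge-C$ and $\phi(\pm d,\tau)\ge cA$. For fixed $K$, $\phi$ is bounded on $|r|\le K\ell$. Evaluating the residual at $r=0$ gives $\dot{\mathcal M}/\mathcal M=-W(y_0,\tau)+O(\omega)$.

(a) The function $f$ satisfies
$$f_\tau=\gamma_r^{-2}f_{rr}+\big(\gamma_\tau\gamma_r^{-1}-\gamma_{rr}\gamma_r^{-3}\big)f_r-(W+\dot{\mathcal M}/\mathcal M)f.$$
Here $\operatorname{Re}\gamma_r^{-2}\ge c$. The coefficient of $f_r$ and the derivative of $\gamma_r^{-2}$ are $O(1/d)$. Multiply by $\bar f$, integrate by parts, and absorb the first-order terms. Since $d^{-2}\le\omega$, (H2) gives
$$\frac d{d\tau}\|f\|^2\le\int\big(C\omega-c\omega^2\min(r^2,d^2)\big)|f|^2\,dr.$$
This holds in integrated form; to justify it, insert a cutoff in $r$ and let its width tend to infinity. Take $K$ large and then $A_0\gg K^2$. We obtain
$$\frac d{d\tau}I^2\le-\omega I^2+C\omega\sup_{|r|\le K\ell}|u|^2.\tag{4.3}$$

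On the real part of the contour, $|f|$ is a subsolution of $\partial_\tau-\partial_r^2-\dot y_0\partial_r-C\omega$. The mean value inequality for subsolutions [17], applied on parabolic cylinders of size $\ell\times\ell^2$, gives
$$|f(r,\tau)|\le C\sup_{\tau'\le\tau}I(\tau')\qquad(|r|\le d).$$
In particular $u^*$ is finite. Integrating (4.3) from $-\infty$ gives $I\le Cu^*$. Since $u=fe^\phi$, (a) follows.

(b) On $|r|\le d$ we have $u_\tau=\mathcal Lu+\rho u$, with the real operator $\mathcal L=\partial_r^2+(\dot y_0-2\phi_r)\partial_r$. Now
$$e^{-3\phi/2}(\mathcal L-\partial_\tau)e^{3\phi/2}=\tfrac32(\phi_{rr}+\dot y_0\phi_r-\phi_\tau)-\tfrac34\phi_r^2\le C\omega-c\omega^2r^2.$$
Hence $(\partial_\tau-\mathcal L)e^{3\phi/2}\ge\omega e^{3\phi/2}-C_1\omega$ for some $C_1$.

Fix a final time $\tau_2$, and let $B=C_2(u^*(\tau_2)+u_0)$ with $C_2$ large. By (a), $|\rho u|\le B\bar\rho e^{3\phi/2}$. At $r=\pm d$, (a) also gives $|u-u_0|\le Be^{-cA}e^{3\phi/2}$. Define
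$$\dot\eta_1=-\omega\eta_1+B\bar\rho,\quad \eta_1(\tau_0)=\delta_0,\qquad \eta=\eta_1+Be^{-cA},\qquad \bar w=\eta e^{3\phi/2}+C_1\int_{\tau_0}^\tau\omega\eta.$$
Since $e^{-cA}$ is nondecreasing, $(\partial_\tau-\mathcal L)\bar w\ge B\bar\rho e^{3\phi/2}$. Also $\bar w\ge|u-u_0|$ on the parabolic boundary. The maximum principle, applied to the real parts of unimodular multiples of $u-u_0$, gives $|u-u_0|\le\bar w$. Finally, both $\eta_1$ and $\int\omega\eta_1$ are at most $\delta_0+B\int\bar\rho$. This proves (b). ∎

### 4.3 Up to the critical window

We return to (2.3), with $d$ and $\omega$ from (3.6), $\gamma$ from (4.1), and $\Phi_0$ from Section 3.1.

**Proposition 1.** *Hypotheses (H1)–(H3) hold, with constants independent of $n$, as long as $A$ exceeds a large constant. In that range $I\le C$, and*
$$|u-1|\le CA^{1-J}e^{3\phi/2}\quad(|r|\le d),\qquad |u-1|\le CA^{1-J}\quad(0\le z\le z_0).$$

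*Proof.* (H1) is immediate from the definitions. For (H2), put $X=|1-z_0/z|\ge c\min(|r|,1)$. By (2.3), (3.1) and Lemma 4,
$$\operatorname{Re}W(\gamma,\tau)-W(y_0,\tau)\ge cN^2dX^2-CNX\ge\tfrac c2\omega^2X^2-C/d.$$
For (H3), we have
$$\phi_r=\tfrac N2(1-e^{-r})Y+\tfrac12-z\sum_{j=1}^JN^{1-j}S_j'.$$
On $|r|\le d$ we have $Y\asymp d^{1/2}$, $|(z-z_0)Y'|\le Y/9$ and $\partial_\tau Y=O(d^{-3/2})$. So Lemma 2 and (3.7) give (H3).

For fixed $n$, $\psi$ is bounded and $\operatorname{Re}z$ is bounded above on the contours. Therefore
$$|f|\le C_n\exp\big(-\tfrac N2(r+ve^{-r}\cos h)\big),$$
and $I$ is bounded. Thus Lemma 5 applies.

Let $\tau_0$ correspond to $T=e^{-n^3}$. By (2.2), $|u-1|\le e^{-n^3/2}$ for $\tau\le\tau_0$ and $0\le z\le z_0e^d$. The range $T\le T_c/2$ contributes at most $Cn^4e^{-cn}$ to $\int_{\tau_0}^\tau\omega e^{-cA}$. In the remaining range $\omega\le C|\dot A|$. Together with (3.7), this gives $\mathcal E\le CA^{1-J}$.

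Lemma 5(b) now gives $u^*\le C+CA^{1-J}u^*$. So $u^*\le C$ when $A$ is large, which proves the bound on $I$ and the first estimate.

On $0\le z\le z_0$, the function $u$ satisfies $u_\tau=z^2u_{zz}+\mathcal Bu_z+\rho u$, where $\mathcal B$ is real and equals $NT>0$ at $z=0$. The maximum principle therefore needs no boundary condition at $z=0$. The initial values, the values at $z=z_0$, and (3.7) give the second estimate. ∎

### 4.4 Across the critical window

Define $\Phi_n(x,s)=\Phi/\mathcal K_n(s)$. From the values of $E_0$, $E_0'$ and $E_1$ at $T_c$, one checks that $\mathcal K_n'/\mathcal K_n=-\mu\kappa^{-1}W(a_c,T)+o(1)$. Hence
$$\partial_s\Phi_n=\frac1{2\kappa}\partial_x^2\Phi_n-W_n\Phi_n,\qquad W_n=\frac\mu\kappa\big(W(z,T)-W(a_c,T)\big)+o(1),\tag{4.4}$$
where the $o(1)$ term depends only on $s$. By (3.8), $W_n\to\kappa(2x^3+sx)$ locally uniformly.

**Proposition 2.** *For each $\Lambda>0$, the functions $\Phi_n$ with $n$ large are uniformly bounded on the set $|s|\le\Lambda$, $\operatorname{dist}(x,[0,\infty))\le\Lambda$.*

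*Proof.* Let $L$ be a large multiple of $1+\Lambda$. Let $\gamma_n(r)$ be the contour (4.1) at $s=-L$, written in the variable $x$, with $r$ rescaled by $\epsilon$. By Proposition 1 and Lemma 3, the $L^2$ norm of $\Phi_n(\cdot,-L)$ on $\gamma_n$ is bounded in $n$.

Fix $\Lambda'$. For $|s_*|\le\Lambda$ and $|x_*|\le\Lambda'$, put
$$f(r,\xi)=\Phi_n\big(\gamma_n(r)+\xi x_*,\,-L+\xi(s_*+L)\big),\qquad 0\le\xi\le1.$$
By Lemma 1 and the form of $G$, this function is well defined and decays rapidly as $r\to\pm\infty$. It solves
$$f_\xi=(s_*+L)\Big(\frac{f_{rr}}{2\kappa\gamma_n'^2}-W_nf\Big)+O(1)f_r.$$

Let $Q_n(r)$ be the value of $\mu\kappa^{-1}N^2Q$ on $\gamma_n$ at $s=-L$. Put $\Theta=\min(|r|,1/\epsilon)$ and $\mathfrak z=|z|+1/|z|$. Recall that $\mu N^2\asymp\epsilon^{-3}$. Formula (3.1) and Lemma 4 give
$$|Q_n|\ge c\,\Theta^3\mathfrak z^2\qquad\text{for }|r|\ge C.$$
For $|T-T_c|\le C\epsilon^2$ we have $\partial_yU=O(\epsilon^2(1+\Theta^2)\mathfrak z^2)$, and the $T$-derivative of $U(z,T)-U(a_c,T)$ is $O(\epsilon(1+\Theta)\mathfrak z^2)$. Therefore, along the path,
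$$|W_n-Q_n|\le C(1+\Theta^2)\mathfrak z^2.$$
Since $\mathfrak z$ is bounded for $|r|\le1/\epsilon$, for every $\eta>0$ we get $|W_n-Q_n|\le\eta|Q_n|+C_\eta$ when $n$ is large.

The arguments of $Q_n$ and $\gamma_n'^{-2}$ are at most $\pi/2-c$ in absolute value, with $c$ independent of $L$. By the choice of $L$, $|\arg(s_*+L)|\le c/2$. So $\operatorname{Re}[(s_*+L)\gamma_n'^{-2}]$ is bounded below by a positive constant, and $\operatorname{Re}[(s_*+L)W_n]\ge-C$. The energy estimate gives $\frac d{d\xi}\|f\|^2\le C\|f\|^2$. Hence
$$\int|\Phi_n(\gamma_n(r)+x_*,s_*)|^2\,dr\le C.$$

Integrate this over $|x_*|\le\Lambda'$ and use the mean value property in $x$. For $\Lambda'\ge6$, this bounds $\Phi_n$ at all points within distance $\Lambda'/2$ of $\gamma_n$. The contour contains a real half-line $[C,\infty)$, and $\Lambda'$ is arbitrary. The proposition follows. ∎

### 4.5 From the critical edge to the origin

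The partition function is the value of $\psi$ at $z=0$, that is, at $x=+\infty$. There $\Phi_n$ is extremely small, so Proposition 2 does not control it directly. We use the fact that the relevant diffusion comes down from infinity in finite time.

**Lemma 6.** *Let $D$ be an increasing $C^1$ function on $[0,\infty)$ with $D(0)=0$, $D\ge cx^{3/2}$ and $D'\le C(1+D)$. There are constants $x_1,C_1$, depending only on $c,C,\kappa$, with the following property. Let $x_2\ge x_1$ and $B\ge0$, and let $u$ be a bounded solution on $[x_2,\infty)\times[0,1]$ of*
$$u_\xi=\frac{u_{xx}}{2\kappa}-\tilde Du_x+\tilde\rho u,\qquad\text{where}\quad |\operatorname{Re}\tilde D-D|\le\frac D{10},\quad \operatorname{Re}\tilde\rho+\frac\kappa2(\operatorname{Im}\tilde D)^2\le B.$$
*If $|u(x_2,\xi)|\le M$ and $|u(x,0)|\le M\exp(\frac32\kappa\int_0^xD)$, then $|u(x,1)|\le C_1e^BM$.*

*Proof.* Write $u$ in polar form. Where $u\ne0$, the function $e^{-B\xi}|u|$ is a subsolution of $\partial_\xi-\mathcal L$, with $\mathcal L=\frac1{2\kappa}\partial_x^2-(\operatorname{Re}\tilde D)\partial_x$.

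Let $X(x,\xi)$ solve $X_\xi=-D(X)/10$ with $X(x,0)=x$, and put $g=\frac32\kappa\int_0^XD$. Since $X_x=D(X)/D(x)$, for $x\ge1$ we have
$$0\le g_x\le\tfrac32\kappa D(x),\qquad g_\xi=-\tfrac1{10}D(x)g_x,\qquad g_{xx}\le C'g_x.$$
Hence
$$e^{-g}(\mathcal L-\partial_\xi)e^g\le g_x\Big(\frac{C'}{2\kappa}-\frac{D(x)}{20}\Big)\le0\qquad\text{for }x\ge x_1.$$
Also $\mathcal Lx<0$. The maximum principle gives $e^{-B\xi}|u|\le Me^g+\eta x$ for every $\eta>0$. Finally, $\int_1^\infty dx/D$ converges, so $X(x,1)$ and $g(x,1)$ are bounded uniformly in $x$. ∎

**Proposition 3.** *For each $\Lambda>0$ there is a constant $C$ such that, for every fixed $x\ge C$,*
$$\limsup_{n\to\infty}\ \sup_{|s|\le\Lambda}\Big|\frac{M_n(e^{-i\pi}T_ce^{\mu s})}{\mathcal N_n(s)}-x^{-\nu}e^{\kappa\theta(x,s)}\Phi_n(x,s)\Big|\le Cx^{-1/2}.$$

*Proof.* We work with $|s|\le\Lambda+2$. In this proof $Y$, $R$, $S_0$, $S_1$, $E_0$ and $E_1$ are taken at $T=T_c$. Put $\zeta=a_ce^{-\epsilon x}$ and $\Delta=a_c-\zeta$ for real $x\ge1$, so that $\Delta\ge c\epsilon$. As a function of $(\zeta,s)$, $\psi(e^{\mu s}\zeta,T_ce^{\mu s})$ satisfies
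$$\frac\kappa\mu\,\psi_s=\zeta^2\psi_{\zeta\zeta}+\big[N(e^{\mu s}\zeta^2-\zeta+T_c)+\kappa\zeta\big]\psi_\zeta+N^2e^{\mu s}\zeta\psi.\tag{4.5}$$
Let $S_*=T\partial_TS_0+\zeta S_0'$, which equals $\frac12(v_c-\zeta-Y)$ by (3.4). Define $u_n(x,s)$ by
$$\psi(e^{\mu s}\zeta,T_ce^{\mu s})=\mathcal N_n(s)\,e^{NS_0(\zeta)+N\mu sS_*(\zeta)+S_1(\zeta)}\,u_n(x,s).$$
For fixed $n$, the functions $u_n$ and $\partial_xu_n$ are bounded, and $u_n(+\infty,s)=M_n/\mathcal N_n$.

*The equation for $u_n$.* Insert the prefactor of $u_n$ into (4.5). The terms of orders $N^2$ and $N$ cancel by the equations for $S_0$ and $S_1$. The terms of order $N^2\mu s$ cancel because $RS_*'+\zeta^2S_0'+\zeta=T_cE_0'$. Since $S_*'=O(\Delta^{-1/2})$ and $S_1'=O(\Delta^{-1})$, the remaining relative residual is
$$O\big(N^2\mu^2\Delta^{-1}+N\mu\Delta^{-3/2}+\Delta^{-2}\big)=O(\epsilon^{-2}).$$
It follows that, uniformly for $x\ge1$,
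$$\partial_su_n=\frac{\partial_x^2u_n}{2\kappa}-\tilde D\,\partial_xu_n+\tilde\rho u_n,\qquad \tilde D=D+O(1),\quad \tilde\rho=O(1),\tag{4.6}$$
where
$$D(x)=\frac{n\epsilon R(\zeta)}{2\zeta}=\frac{n\epsilon}2(e^{\epsilon x}-1)\sqrt{(a_c-\zeta)(b_c-\zeta)}.$$
This $D$ satisfies the assumptions of Lemma 6 uniformly in $n$, and it tends to $2x^{3/2}$.

*A bound for $u_n$.* Unwinding the definitions, we find $\Phi_n(x-\epsilon s/2,s)=u_ne^{\Xi_n}$, where
$$\Xi_n=-\kappa\int_0^xD-\tfrac12N\mu sY+\tfrac12\epsilon x+S_1-\log(c_*\epsilon^\nu)+o(1)$$
uniformly for $x\ge1$. For fixed $x$, we have $\Xi_n\to-\kappa\theta+\nu\log x$. Uniformly in $x$, we have $N\mu Y\le C\sqrt x$ and, by (3.5), $|S_1-\log(c_*\epsilon^\nu)|\le C(1+\log x)$. So Proposition 2 gives
$$|u_n|\le C\exp\Big(\tfrac32\kappa\int_0^xD\Big).$$
Apply Lemma 6 on the horizontal segments $[s-1,s]$. It yields $|u_n|\le C$ for all $x\ge x_2$ and $|s|\le\Lambda+1$.

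*The value at infinity.* The function $u_n$ is holomorphic in $s$, so $|\partial_su_n|\le C$ for $|s|\le\Lambda$. Then (4.6) is a first-order equation for the bounded function $\partial_xu_n$, with a bounded source. Solving it from infinity gives
$$|\partial_xu_n|\le C\int_x^\infty e^{-\kappa D(x)(x'-x)}\,dx'\le\frac C{D(x)}\le Cx^{-3/2}.$$
Hence $|u_n(+\infty,s)-u_n(x,s)|\le Cx^{-1/2}$. By Proposition 2 and Cauchy's estimate, the shift $\epsilon s/2$ has no effect in the limit. ∎

## 5. Proof of the main results

### 5.1 Proof of Theorem 3

Take $z=0$ in Proposition 1. There $\psi=M_n(e^{-i\pi}T)$ and $\psi_0=\exp(\kappa^{-1}\sum_{j\le J}N^{2-j}F_j)$. ∎

### 5.2 Proof of Theorems 1 and 2

*Existence.* Take $J=2$. By Proposition 2, $(\Phi_n)$ is a normal family on $\mathbb C^2$. By (4.4), every subsequential limit is an entire solution of (1.2).

For fixed $s<0$, the rescaled contours (4.1) converge to $x_0\mathcal C$. In the limit, $\ell/\epsilon\asymp x_0^{-1/4}$ and $A\asymp x_0^{5/2}$. By Lemma 3, $\Phi_0/\mathcal K_n\to\Psi^{(0)}e^{\ell_2}$. So the bound $I\le C$ in Proposition 1, with Fatou's lemma, gives property 1. The bound on $u-1$ gives property 2.

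*Uniqueness.* Hypotheses (H1)–(H3) are invariant under rescaling $y$ by $\epsilon$ and $\tau$ by $\epsilon^2$. They are also invariant under multiplying $\Phi$ and $\Phi_0$ by a positive function of time. They therefore pass to the limit. For large negative $s$ they hold for (1.2), with
$$y=-x,\qquad \tau=\frac s{2\kappa},\qquad d=\delta x_0,\qquad \omega\asymp x_0^{1/2},\qquad \Phi_0=\Psi^{(0)}e^{\ell_2},\qquad \bar\rho=O(x_0^{-9/2}).$$
Here $\mathcal E\le Cx_0^{-5/2}$, uniformly in $\tau_0$.

Apply Lemma 5 to the difference of two solutions with properties 1 and 2. For this difference $I$ is bounded, and $u^*(\tau)\to0$ as $\tau\to-\infty$. By part (a), part (b) applies with $u_0=0$ and $\delta_0=Cu^*(\tau_0)$. It gives
$$u^*(\tau)\le Cu^*(\tau_0)+Cx_0^{-5/2}u^*(\tau).$$
Letting $\tau_0\to-\infty$ shows that $u^*(\tau)=0$ for large negative $\tau$. The difference is entire, so it vanishes identically. Consequently the whole sequence $\Phi_n$ converges to $\Psi_\beta$.

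*The limits (1.3), (1.4) and (1.5).* Proposition 3 now gives, for all large $x$,
$$\limsup_{n\to\infty}\ \sup_{|s|\le\Lambda}\Big|\frac{M_n(e^{-i\pi}T_ce^{\mu s})}{\mathcal N_n(s)}-x^{-\nu}e^{\kappa\theta}\Psi_\beta(x,s)\Big|\le Cx^{-1/2}.$$
The first term does not depend on $x$, and the second does not depend on $n$. Hence both converge uniformly on $|s|\le\Lambda$, to the same holomorphic limit. This proves (1.3) and (1.5).

Now divide the formula of Theorem 3 by $\mathcal N_n$, let $n\to\infty$, and use (3.9). This gives (1.4), with relative error $O(|s|^{5(1-J)/4})$ after the term $j=J$.

*Order and zeros.* Repeat the proof of Proposition 2 for $\Psi_\beta$, with $\Lambda\ge1$, $L=C\Lambda$ and $\Lambda'=C\Lambda^{1/2}$. The norms involved are finite by Fatou's lemma. By property 1, the initial norm is at most $e^{C\Lambda^{5/2}}$. By homogeneity, the constant $C_\eta$ is $O(\Lambda^{3/2})$, so the growth factor is also at most $e^{C\Lambda^{5/2}}$. Thus
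$$|\Psi_\beta(x,s)|\le e^{C\Lambda^{5/2}}\qquad(x\ge0,\ |s|\le\Lambda+1).$$

The function $u=x^{-\nu}e^{\kappa\theta}\Psi_\beta$ is bounded for $x\ge1$, by (1.3). It satisfies the equation of Lemma 6 with
$$D=2x^{3/2},\qquad \tilde D=D+\frac s{2\sqrt x}-\frac\nu{\kappa x},\qquad \tilde\rho=O(\Lambda^2).$$
Taking $x_2=C\Lambda^{1/2}$ in that lemma gives $|\mathcal Z_\beta(s)|\le e^{C\Lambda^{5/2}}$ for $|s|\le\Lambda$.

By (1.4), $\log|\mathcal Z_\beta(s)|\sim-c|s|^{5/2}$ on the negative axis. Hadamard's minimum modulus theorem therefore rules out any order below $5/2$. An entire function of non-integer order has infinitely many zeros. This completes the proof of Theorem 1.

*The case $\beta=2$.* By Heine's formula, $M_n(e^{-i\pi}T)$ is a constant multiple of the Hankel determinant $D_n$ of [23], with $\alpha=0$ and $t=-T$. Let $y$ be the corresponding tritronquée solution, and put $s^*=(T-T_c)/(\mu T_c)$. Theorem 2 of [23] states that, for bounded real $s^*$ away from the poles of $y$,
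$$\frac d{dt}\Big(t\frac d{dt}\log D_n\Big)=-\frac{n^2}4\Big(\sqrt{\frac{a_c}{b_c}}+\sqrt{\frac{b_c}{a_c}}-2\Big)+\frac{n^{8/5}(b_c-a_c)^{4/5}}{2(2a_c)^{1/5}v_c}\,y(s^*)+O(n^{7/5}).$$
We have $s^*=s+O(\mu)$ and $\sqrt{a_c/b_c}=p_c$. The cubic equation for $p_c$ gives
$$\tfrac14(p_c+p_c^{-1}-2)=\frac{1+p_c}{1-3p_c}=E_0'(T_c).$$
Multiplying the expansion by $\mu^2t$ therefore yields
$$\partial_s^2\log M_n=P_n''-y(s)+o(1).$$
On the other hand, (1.5) may be differentiated away from the zeros of $\mathcal Z_2$. So $(\log\mathcal Z_2)''=-y$ on a real interval, and hence everywhere. This completes the proof of Theorem 2. ∎
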